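\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\par\nopagebreak}

\begin{document}

\title[A periodic Liouville problem]{Saddle support functions and the Liouville problem for periodic variational integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

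\begin{abstract}
Let $L(x,u,p)$ be a smooth uniformly elliptic Lagrangian, periodic in $(x,u)\in\R^n\times\R$. Moser and Struwe proved that, when $L$ does not depend on $u$, an entire minimizer of linear growth stays at bounded distance from a linear function. We ask whether this Liouville theorem holds for minimizers of general $L$.

We show that it fails in every dimension $n\geq3$. The counterexample has bounded gradient, yet it tends linearly to $+\infty$ at both ends of one line and to $-\infty$ at both ends of another. In particular, it has no rotation vector.

The asymptotic data come from a polyhedral saddle support function on $\Sph^2$. We calibrate this function by a vector field of strictly negative divergence and pin its faces by periodic wells. The strict sign absorbs the errors caused by smoothing the Lagrangian, uniformly over all scales.
\end{abstract}
\maketitle

\section{Introduction}

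Entire minimizers of periodic variational integrals are the higher-dimensional counterpart of the minimal orbits of Aubry--Mather theory. Following Moser \cite{Mo}, consider a smooth function $L(x,u,p)$ on $\R^n\times\R\times\R^n$, of period one in $x_1,\dots,x_n,u$, such that for some $\lambda>0$
\begin{equation}\label{eq:moser}
\begin{gathered}
\lambda I\leq L_{pp}\leq\lambda^{-1}I,\qquad
|L_{pu}|+|L_{px}|\leq\lambda^{-1}(1+|p|),\\
|L_{uu}|+|L_{ux}|+|L_{xx}|\leq\lambda^{-1}(1+|p|^2).
\end{gathered}
\end{equation}
A function $u$ is a \emph{minimizer} if no compactly supported variation decreases $\int L(x,u,\nabla u)\,dx$. An entire minimizer is \emph{planelike} if $u(x)-\alpha\cdot x$ is bounded for some $\alpha\in\R^n$, called its rotation vector. Moser proved that a minimizer whose graph has no self-intersections in the torus $\R^{n+1}/\Z^{n+1}$ is planelike and has bounded gradient. These minimizers were classified by Bangert \cite{Ba}.

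The converse is a problem of Liouville type: \emph{is every entire minimizer of linear growth planelike?} For $n=1$ the answer is yes, since minimizers have no self-intersections. Moser and Struwe \cite{MS} answered it affirmatively in every dimension when $L$ does not depend on $u$, extending the linear theory of Avellaneda and Lin \cite{AL}. Dependence on $u$ introduces a zeroth-order term into the equation for the difference of two solutions, and their method no longer applies. For general $L$, Bangert \cite{Ba} excluded self-intersections when $u$ is already known to be planelike and $(\alpha,1)$ is rationally independent; see \cite{JV} for the relation with De Giorgi's conjecture. The Allen--Cahn minimizers found by Liu, Wang and Wei \cite{LWW} for $n\geq8$ are not one-dimensional, but they are bounded and hence planelike. To our knowledge the general question has remained open. We show that the answer is negative from dimension three on.

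\begin{theoremx}\label{thm:main}
For every $n\geq3$ there exist a smooth $\Z^{n+1}$-periodic Lagrangian $L$ satisfying \eqref{eq:moser} and an entire minimizer $u\in C^\infty(\R^n)$ such that
\begin{enumerate}
\item $\sup_{\R^n}|\nabla u|<\infty$;
\item for all sufficiently large $|t|$,
\begin{equation}\label{eq:saddle}
u(t,-t,0,\dots,0)\leq-\frac{|t|}2,\qquad
u(t,t,0,\dots,0)\geq\frac{|t|}2.
\end{equation}
\end{enumerate}
In particular, there is no $\alpha$ with $u(x)=\alpha\cdot x+o(|x|)$, and $u$ is not planelike.
\end{theoremx}

\begin{remark}
By Moser's theorem, the graph of $u$ intersects itself in the torus. Thus minimality and a gradient bound do not imply the absence of self-intersections, already for $n=3$.
\end{remark}

\begin{remark}
The construction says nothing about $n=2$. Our Lagrangian is a multiple of $|p|^2$, up to a constant, for large $|p|$. We do not know whether it can be taken of the special form $\frac12|p|^2+V(x,u)$.
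\end{remark}

Theorem~\ref{thm:main} follows from an estimate for Dirichlet problems that is uniform in the size of the domain.

\begin{theoremx}\label{thm:dirichlet}
There exist a smooth $\Z^4$-periodic Lagrangian $L$ satisfying \eqref{eq:moser} with $n=3$, a piecewise linear one-homogeneous function $f$ on $\R^3$, and constants $C,r_0$ with the following property. If $\rho\geq r_0$ and $u$ is a minimizer in $B_\rho$ with boundary values $f$, then
\[
|u(x)|\leq C(1+|x|)\quad\text{in }B_\rho,
\]
and \eqref{eq:saddle} holds for $r_0\leq|t|\leq\rho/3$.
\end{theoremx}

At large scales minimizers are governed by the minimal average action. By the work of Senn \cite{Se1,Se2}, this function is strictly convex but may have corners at rational slopes, so De Giorgi's theorem does not apply to it. A one-homogeneous blow-down would restrict to a \emph{saddle support function} on the unit sphere. On $\Sph^2$, nontrivial functions of this kind were discovered by Martinez-Maure \cite{MM}, and Panina \cite{Pa} obtained them from hyperbolic virtual polytopes. The idea of using them in degenerate variational problems is due to Mooney \cite{Moo}, who addressed the regularity question of De Silva and Savin \cite{DS}. Here the Lagrangian must be smooth and uniformly elliptic, and any degeneracy has to be produced by averaging.

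Our use of saddle data also draws on the work of Ge, Lai and Zhu \cite{GLZ} on hemisphere rigidity. They show that nontrivial saddle Codazzi tensors exist on $\Sph^m$, $m\geq2$, only for $m=2$, and they turn these exceptional data into a three-dimensional counterexample. For this they attach to the data a divergence-free tensor with a sign. Where the sign degenerates they solve their problem exactly, and elsewhere a strict inequality absorbs the errors. Our argument has a similar division. Our saddle data form a polyhedral function $f$ with seventeen slopes, and the auxiliary object is a vector field of strictly negative divergence. On the faces of $f$ no error proportional to volume can be tolerated, and periodic wells make these faces exact minimizers. Along the edges, the divergence absorbs the error.

Closed semicircles, which drive the rigidity results of \cite{GM,GLZ}, reappear as the main constraint on $f$. Each convex edge must be rounded with the help of a positive concave one-homogeneous function, and no such function exists on an arc containing two antipodal points. Four pairs of nearby slopes are built into $f$ in order to keep all these arcs shorter than $\pi$.

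Section~\ref{sec:calibration} constructs and calibrates the saddle data. Section~\ref{sec:lagrangian} defines the Lagrangian and proves three local estimates for its minimizers. Section~\ref{sec:scales} carries the saddle shape from one scale to the next and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:dirichlet}.

\section{Calibration of a saddle support function on $\Sph^2$}\label{sec:calibration}

We work in $\R^3$ and write $\ell_p(x)=p\cdot x$. Set
\[
Tp=(p_2,-p_1,-p_3),\qquad Jp=(-p_2,-p_1,-p_3),\qquad d=(-1,1,0).
\]
For a function $u$, define $u^*(x)=-u(-T^{-1}x)$. Then $\ell_p^*=\ell_{Tp}$, and an upper bound for $u^*$ is a lower bound for $u$. Only the following statement is used in later sections.

\begin{theorem}\label{thm:calibration}
There exist an integer $N\geq2$, a finite set $Z\subset N^{-1}\Z^3$ with $0\in Z=TZ$, a Lipschitz convex function $F=F\circ T$ such that $\partial F(w)$ has nonempty interior for each $w\in Z$, and a piecewise linear one-homogeneous function $f$ with slopes in $Z$ such that
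\begin{equation}\label{eq:f}
f^*\leq f,\qquad f(\pm d)\leq-N.
\end{equation}
Moreover, there exist functions $\psi_\tau$, nondecreasing in $\tau>0$ and satisfying $\psi_\tau(rx)=r\psi_{r\tau}(x)$, constants $\varepsilon,c_0\in(0,\frac14)$, and a zero-homogeneous function $\varpi$ with $0<\varpi\leq1$ a.e., such that the following hold in $B_1$ for $0<\tau\leq4\varepsilon$.
\begin{enumerate}
\item The functions $\psi_\tau$ are uniformly Lipschitz, and $f\leq\psi_\tau\leq f+|x|/2$.
\item There is a vector field $W_\tau$ with
\[
W_\tau\in\partial F(\nabla\psi_\tau)\quad\text{a.e.},\qquad
\dv W_\tau\leq-\varpi/|x|.
\]
Both $\psi_\tau(x)$ and $W_\tau(x)$ are bounded semialgebraic functions of $(x,\tau)$.
\item If $\psi_\tau(x)\neq\ell_w(x)$ for all $w\in Z$, then $\psi_\tau(x)=\ell_m(x)+\tau h(x)^2$ and $h(x)\geq c_0|x|$. Here $(m,h)$ belongs to a fixed finite list, and $h$ is one-homogeneous.
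\item If $\frac18\leq|x|\leq\frac14$, then either $\psi_{4\varepsilon}(x)\geq\psi_{2\varepsilon}(x)+c_0$, or there is $w\in Z$ such that $\ell_w(x)\leq\psi_{4\varepsilon}(x)$ and $\psi_{2\varepsilon}\leq\ell_w$ on $B_{c_0}(x)$.
\end{enumerate}
\end{theorem}

Four parameters enter the proof. They are chosen in the order $N,\nu,\delta,\varepsilon$, with $N$ large and the others small.

\subsection{The saddle data}

Let $Z$ consist of the points
\[
z_1=N(1,0,-1),\quad z_2=N(0,-1,1),\quad z_3=N(-1,0,-1),\quad z_4=N(0,1,1),
\]
\[
w^\pm_{ij}=(2i,-2j,|j|-|i|)\pm\frac{ij}N(-2i,-2j,3),\qquad i,j\in\{-1,0,1\}.
\]
Since $w^+_{ij}=w^-_{ij}$ when $ij=0$, there are seventeen points. The map $T$ permutes $z_1,\dots,z_4$ cyclically, $J$ exchanges $z_1\leftrightarrow z_2$ and $z_3\leftrightarrow z_4$, and
\[
Tw^\pm_{ij}=w^\pm_{-j,i},\qquad Jw^\pm_{ij}=w^\mp_{ji}.
\]
Thus $Z$ is invariant under the group $\Gamma=\langle T,J\rangle$ of order eight. Put $\Gamma_0=\{1,T^2,J,T^2J\}$. A \emph{row} is one of the eight lists
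\[
R_j=(z_3,w^+_{-1,j},w^+_{0,j},w^+_{1,j},z_1),\qquad JR_j,\qquad E=(z_1,z_2),\qquad T^2E,
\]
where $j\in\{-1,0,1\}$. Its \emph{edges} join consecutive entries. Up to reversing the order, $T^2R_j=R_{-j}$ and $JE=E$, so $\Gamma_0$ permutes the rows. Define
\[
\Phi_R=\max_{p\in R}\ell_p,\qquad f=\min_R\Phi_R.
\]

\begin{lemma}\label{lem:minimax}
The function $f$ satisfies \eqref{eq:f}.
\end{lemma}

\begin{proof}
We have $f^*=\max_{R'}\min_{p\in TR'}\ell_p$. It therefore suffices to see that each row $R$ meets each $TR'$. Now $R_j\cap TR_k$ contains $w^+_{-k,j}$, and $JR_j\cap TJR_k$ contains $w^-_{jk}$. For the remaining pairs, note that the points $z_i$ in a row form one of the sets $\{z_1,z_3\}$, $\{z_2,z_4\}$, $\{z_1,z_2\}$, $\{z_3,z_4\}$. Those in $TR'$ form, respectively, $\{z_2,z_4\}$, $\{z_1,z_3\}$, $\{z_2,z_3\}$, $\{z_4,z_1\}$. Hence each remaining pair shares some $z_i$. Finally, $\Phi_E(d)=\Phi_{T^2E}(-d)=-N$.
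\end{proof}

Each row will be used only on a cone $U_R=\{\chi_R>0\}$. Write $s=x_2-x_1$ and $t=x_1+x_2$, fix $0<\nu\leq1/100$, and put
\[
\chi_{R_j}=\bigl(4x_3+\tfrac12|t|-|s|\bigr)_+,\qquad
\chi_E=(s-\nu|x|)_+.
\]
For the other rows set $\chi_{JR_j}=\chi_{R_j}\circ J$ and $\chi_{T^2E}=\chi_E\circ T^2$. Notice that $J$ preserves $s$ and changes the signs of $t$ and $x_3$.

We say that $R'$ \emph{undercuts} $R$ at $x$ if $\ell_p(x)<\Phi_R(x)$ for all $p\in R'$, with the possible exception of a single point of $R\cap R'$. This is an open condition on $x$.

\begin{lemma}\label{lem:undercut}
If $N$ is large and then $\nu$ is small, the following hold for $x\neq0$.
\begin{enumerate}
\item If $\chi_E(x)=0$, then $R_1$ or $JR_1$ undercuts $E$ at $x$.
\item If $\chi_{R_j}(x)=0$, then some row $R'$ with $\chi_{R'}(x)>0$ undercuts $R_j$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), by openness and compactness we need only treat $s\leq0$. Applying $J$ if necessary, assume that $x_3>0$, or that $x_3=0$ and $t\geq0$. Put $a=x_1-x_3$, $b=x_3-x_2$ and $\gamma=\max(a,b)$. Then $\Phi_E(x)=N\gamma$, and $a+b=-s\geq0$ gives $|a|,|b|\leq\gamma$. We compute
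\begin{align*}
w^+_{1,1}\cdot x&=2(a+b)+N^{-1}(2b-2a-x_3),\\
w^+_{0,1}\cdot x&=2b-x_3,\\
w^+_{-1,1}\cdot x&=2(b-a)-4x_3-N^{-1}(2a+2b+3x_3),\\
z_3\cdot x&=-N(a+2x_3).
\end{align*}
The first three numbers are at most $5\gamma-x_3/N$. If $x_3>0$, all four are therefore less than $N\gamma$. If $x_3=0$, then $a=\gamma>0$ and the same conclusion holds. So $R_1$ undercuts $E$, with exceptional point $z_1$.

For (2), applying $T^2$ if necessary, assume $s\geq0$. Then $s\geq4x_3+\frac12|t|$, and $\Phi_{R_j}(x)\geq N(|x_1|-x_3)$. If $s>\nu|x|$, then $\chi_E(x)>0$ and $|x_1|+x_2\geq s>2x_3$. This says that $z_2\cdot x<N(|x_1|-x_3)$, so $E$ undercuts $R_j$.

If $s\leq\nu|x|$, then $4x_3+\frac12|t|\leq|x|/100$, which forces $x_3<-|x|/20$. Hence $\chi_{JR_0}(x)>0$, and for large $N$
\[
\Phi_{JR_0}(x)\leq\max\{N(|x_2|-|x_3|),\,4|x|\}<N(|x_1|+|x_3|).
\]
Thus $JR_0$ undercuts $R_j$.
\end{proof}

Part (1) is the point at which the splitting of $w^+_{ij}$ from $w^-_{ij}$ is needed. Without the terms of order $1/N$, the required strict inequality would fail at $\pm(1,1,1)$.

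\subsection{The convex integrand}

Assign to the points of $Z$ the $\Gamma$-invariant heights
\[
g(z_k)=N,\qquad g(w^\pm_{ij})=|i|+|j|.
\]
Let $[a_{jk},b_{jk}]$, $k=1,\dots,4$, be the edges of $R_j$ in order, and put
\[
(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(-1,-\tfrac12,\tfrac12,1),\qquad\mu=10^{-3}.
\]
As $N\to\infty$, the direction of $b_{jk}-a_{jk}$ tends to that of $(1,0,-\kappa_k)$. To this edge we attach the vector
\[
V_{jk}=\bigl(\alpha_{jk},\,-\tfrac32j-\tfrac15\kappa_k,\,\mu-1\bigr),
\]
where $\alpha_{jk}$ is determined by $V_{jk}\cdot(b_{jk}-a_{jk})=g(b_{jk})-g(a_{jk})$. This equation gives $\alpha_{jk}=\mu\kappa_k+O(1/N)$. To the edge $[z_1,z_2]$ we attach $V_E=-20d$. A \emph{marked edge} is a $\Gamma$-image $([a,b],V)$ of one of these thirteen pairs.

\begin{lemma}\label{lem:exposed}
Let $N$ be large. For each marked edge $([a,b],V)$, the function $p\mapsto V\cdot p-g(p)$ attains its maximum over $Z$ exactly at $a$ and $b$.
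\end{lemma}

\begin{proof}
For $V_E$ the values are $19N$ at $z_1,z_2$, $-21N$ at $z_3,z_4$, and $O(1)$ elsewhere. For $V_{jk}=(\alpha,\beta,\mu-1)$, the value at $w^\pm_{il}$ is
\[
\bigl(2i\alpha-\mu|i|\bigr)+\bigl(-2l\beta-(2-\mu)|l|\bigr)
\pm\frac{il}N\bigl(-2i\alpha-2l\beta+3\mu-3\bigr).
\]
The first bracket tends to $\mu(2i\kappa_k-|i|)$. This limit is maximal exactly at $i=\sgn\kappa_k$ if $|\kappa_k|=1$, and exactly at $i\in\{0,\sgn\kappa_k\}$ if $|\kappa_k|=\frac12$. The second bracket is maximal exactly at $l=j$. For $i=\sgn\kappa_k$ and $l=j\neq0$, the coefficient of $\pm1/N$ is at least $\frac25|\kappa_k|-6\mu>0$. So the value at $w^+_{ij}$ exceeds that at $w^-_{ij}$.

The values at $z_1,z_3$ are $N(\pm\alpha-\mu)$, and those at $z_2,z_4$ are $N(\mp\beta-2+\mu)$. They tend to $-\infty$, except at an endpoint of the edge. Finally, the values at the two endpoints agree by the choice of $\alpha$.
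\end{proof}

We shall need to know when an edge carries more than one mark. The thirteen marked edges above are permuted by $T^2$, apart from $[z_1,z_2]$, whose stabilizer $\{1,J\}$ fixes $V_E$. The elements $T^{\pm1},J,T^2J$ send an edge of $R_j$ to a segment that is an edge of no $R_l$. The two remaining elements of $\Gamma$ are $\diag(-1,1,1)$ and $\diag(1,-1,1)$, and they exchange the superscripts $\pm$. It follows that $[z_1,z_2]$ and the edges of $R_{\pm1}$ carry one mark. An edge of $R_0$ carries two, namely $V_{0k}$ and $\diag(1,-1,1)V_{0k}$.

For a marked edge $\mathsf e=([a,b],V)$, let $\Pi$ be the orthogonal projection onto $(b-a)^\perp$. Define
\[
F_{\mathsf e}(p)=g(a)+V\cdot(p-a)+\delta|\Pi(p-a)|,\qquad
F=\max_{\mathsf e}F_{\mathsf e}.
\]
The function $F$ is convex, Lipschitz and $\Gamma$-invariant. By Lemma~\ref{lem:exposed}, for small $\delta$ we have
\begin{equation}\label{eq:exposed}
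F_{\mathsf e}=g\ \text{ on }\{a,b\},\qquad F_{\mathsf e}<g\ \text{ on }Z\setminus\{a,b\}.
\end{equation}
Thus $F=g$ on $Z$, and both $\partial F(a)$ and $\partial F(b)$ contain the disc of radius $\delta$ about $V$ orthogonal to $b-a$. Each point of $Z$ lies on two nonparallel marked edges, so $\partial F$ has nonempty interior there.

To each edge of $R_j$ or $E$ we also attach the concave function
\[
h(x)=\lambda\cdot x-|\Pi x|,\qquad
\lambda=\begin{cases}
\Pi(0,-2\sgn\kappa_k,50)&\text{for }[a_{jk},b_{jk}],\\
2\nu^{-1}d&\text{for }[z_1,z_2].
\end{cases}
\]
In both cases $\Pi\lambda=\lambda$ and $|\lambda|>1$. Hence $\xi=\nabla h/|\nabla h|$ is defined off the line $\Pi x=0$, is orthogonal to $b-a$, and belongs to $W^{1,1}_{\rm loc}$. In the plane $(b-a)^\perp$, the Hessian of $h$ is $-|\Pi x|^{-1}$ times the projection orthogonal to $\Pi x$. Since $\nabla h\cdot x=h$, we obtain
\begin{equation}\label{eq:divxi}
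\dv\xi=-\frac{h^2}{|\Pi x|^3|\nabla h|^3}<0\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lem:subgradient}
For each of the thirteen edges, with midpoint $m=(a+b)/2$,
\[
V+\delta\xi(x)\in\partial F(p)
\]
for $p=a$, for $p=b$, and for $p=m+\sigma\nabla h(x)$ whenever $\sigma\geq0$ is small, uniformly in $x$.
\end{lemma}

\begin{proof}
The vector $V+\delta\xi(x)$ is a subgradient of $F_{\mathsf e}$ at these points, so we need only check that $F=F_{\mathsf e}$ there. At $a$ and $b$ this is \eqref{eq:exposed}. If $\mathsf e'$ lies on a different segment, convexity and \eqref{eq:exposed} give $F_{\mathsf e'}(m)<F_{\mathsf e}(m)$, and this inequality persists near $m$. There remains the second mark $\mathsf e'$ on an edge of $R_0$. Such an edge lies in the plane $p_2=0$, and $F_{\mathsf e}-F_{\mathsf e'}=-\frac25\kappa_kp_2$. As $\lambda_2=-2\sgn\kappa_k$, the derivative $\partial_2h$ has the sign of $-\kappa_k$. Hence $F_{\mathsf e}\geq F_{\mathsf e'}$ at $m+\sigma\nabla h(x)$.
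\end{proof}

\subsection{Calibration of a single row}

For $R=R_j$ or $R=E$, round each edge by inserting a ramp:
\begin{equation}\label{eq:S}
S_R^\tau=\max\Bigl\{\Phi_R,\ \max_{\text{edges of }R}\bigl(\ell_m+\tau h_+^2\bigr)\Bigr\}.
\end{equation}
The functions and fields attached to $JR_j$ and $T^2E$ are defined by applying $J$ and $T^2$. For an edge $[a,b]$ we write $y=(b-a)\cdot x$.

\begin{lemma}\label{lem:row}
If $N$ is large and $\delta,\varepsilon$ are small, there is $c>0$ with the following properties. Each $U_R$ is divided by planes into sectors, one for each edge of $R$. For $\tau\leq4\varepsilon$, on the part of the sector of $[a,b]$ in $B_1$:
\begin{enumerate}
\item every term in \eqref{eq:S} other than $\ell_a$, $\ell_b$ and the ramp of $[a,b]$ is at most $\max(\ell_a,\ell_b)-c|x|$, so that
\[
S_R^\tau=\ell_m+\max\{|y|/2,\ \tau h_+^2\};
\]
\item $h\geq c|x|$ wherever $|y|\leq c|x|$, and in particular wherever $|y|\leq8\varepsilon h_+^2$.
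\end{enumerate}
The field $W_R$, equal to $V+\delta\xi$ on each sector, satisfies
\begin{equation}\label{eq:row}
W_R\in\partial F(\nabla S_R^\tau)\quad\text{a.e. in }U_R\cap B_1,\qquad
\dv W_R\leq-\varpi/|x|\quad\text{in }U_R,
\end{equation}
where $\varpi$ is the minimum of $1$ and of the functions $\delta|x||\dv\xi|$ over all edges of all rows.
\end{lemma}

\begin{proof}
For $R=E$ there is a single sector, and $h\geq|x|$ on it. Let $R=R_j$. On $\overline{U_R}$ we have
\[
|x_2|\leq8x_3+3|x_1|.
\]
Consider the four planes $\{y=0\}$ of the edges, which are close to the planes $\{x_1=\kappa_kx_3\}$. Consider also the three planes orthogonal to
\[
n_k=\bigl(1,\tfrac1{100},-\kappa_k'\bigr),\qquad
(\kappa_1',\kappa_2',\kappa_3')=(-\tfrac34,0,\tfrac34).
\]
Let $x\in\overline{U_R}\setminus\{0\}$. If $|x_1|\geq2x_3$, then $|x_3|\leq|x_1|/2$ and $|x_2|\leq7|x_1|$, so all seven defining linear forms have the sign of $x_1$. If $|x_1|\leq2x_3$, then $|x_2|\leq14x_3$, and on $n_k^\perp$ the ratio $x_1/x_3$ is within $0.14$ of $\kappa_k'$. Thus, for large $N$, the seven planes are disjoint in $\overline{U_R}\setminus\{0\}$ and the two families alternate.

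Cut $U_R$ along the planes $n_k^\perp$. On the $k$-th sector, the forms $y$ of the earlier edges are at least $c|x|$, and those of the later edges are at most $-c|x|$. Since $\tau h_+^2\leq C\varepsilon|x|$, this proves (1). On $\{y=0\}\cap\overline{U_R}$ we have $\Pi x=x$ and $|x|\leq15x_3$, so
\[
h\geq50x_3-2|x_2|-|x|\geq7x_3\geq\tfrac7{15}|x|.
\]
Compactness gives (2).

By (1), $\nabla S_R^\tau$ is a.e. equal to $a$, $b$ or $m+2\tau h_+\nabla h$. Lemma~\ref{lem:subgradient} gives the first part of \eqref{eq:row}. Inside the sectors, the second part is \eqref{eq:divxi}. Across $n_k^\perp$, the normal component of $W_R$ jumps by a positive multiple of
\[
n_k\cdot(V_{j,k+1}-V_{jk})+O(\delta)
=(\kappa_{k+1}-\kappa_k)\bigl(\mu-\tfrac1{500}\bigr)+O(N^{-1}+\delta),
\]
which is negative.
\end{proof}

\subsection{Gluing the rows}

Two rows can coincide on an open set on which $F$ is not differentiable at their common slope. The choice between their fields then matters, and the functions $\chi_R$ make this choice.

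\begin{lemma}\label{lem:ties}
For any two rows, almost everywhere in $U_R\cap U_{R'}$,
\[
(\chi_{R'}\nabla\chi_R-\chi_R\nabla\chi_{R'})\cdot(W_R-W_{R'})\leq0.
\]
\end{lemma}

\begin{proof}
The three rows $R_j$ have the same cutoff, and $U_E\cap U_{T^2E}=\emptyset$. Up to the action of $\Gamma_0$, two cases remain.

Let $R=R_j$ and $R'=E$. Then $|W_R-W_E-20d|\leq3$. Since $s>0$ on $U_E$,
\[
d\cdot\nabla\chi_R=-2,\quad|\nabla\chi_R|\leq5,\qquad
d\cdot\nabla\chi_E\geq1,\quad|\nabla\chi_E|\leq2.
\]
Hence $\nabla\chi_R\cdot(W_R-W_E)<0<\nabla\chi_E\cdot(W_R-W_E)$.

Let $R=R_j$ and $R'=JR_l$. The cutoffs are $A\pm4x_3$, where $A=\frac12|t|-|s|>4|x_3|$ and $|\nabla A|<1.6$. The first factor in the statement is $8A(0,0,1)-8x_3\nabla A$. The third component of $W_R-W_{R'}$ is at most $-1.9$, and its horizontal part has length at most $3.5$. The product is therefore at most $-15.2A+11.2A<0$.
\end{proof}

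\begin{proof}[Proof of Theorem~\ref{thm:calibration}]
Set $\psi_\tau=\min_RS_R^\tau$. Monotonicity, the scaling law and property (1) follow from \eqref{eq:S} when $\varepsilon$ is small.

\step{Step 1: the minimum is attained where a cutoff is positive.}
If $R'$ undercuts $R$ at $x$, then $\ell_m(x)<\Phi_R(x)$ for the midpoint of every edge of $R'$. Apply Lemma~\ref{lem:undercut} on the compact sets $\{\chi_R=0\}\cap\Sph^2$. It gives a uniform margin, so for small $\varepsilon$ the undercutting row satisfies $S_{R'}^\tau(x)\leq\Phi_R(x)\leq S_R^\tau(x)$. After at most two such replacements we reach a row with positive cutoff. Thus for each $x\in B_1\setminus\{0\}$ there is $R$ with
\begin{equation}\label{eq:active}
\psi_\tau(x)=S_R^\tau(x),\qquad\chi_R(x)>0.
\end{equation}
Property (3) now follows from Lemma~\ref{lem:row}.

\step{Step 2: the vector field.}
For $k>0$, consider the partition of unity on $B_1\setminus\{0\}$ given by
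\[
\pi_R=\frac{\chi_Re^{-kS_R^\tau}}{\sum_{R'}\chi_{R'}e^{-kS_{R'}^\tau}}.
\]
It is locally Lipschitz, and $\pi_R$ vanishes outside $U_R$. With $X_R=\nabla\log\chi_R-k\nabla S_R^\tau$, differentiation gives
\[
\sum_R\nabla\pi_R\cdot W_R
=\frac12\sum_{R,R'}\pi_R\pi_{R'}(X_R-X_{R'})\cdot(W_R-W_{R'})\leq0.
\]
The inequality follows from Lemma~\ref{lem:ties} and the monotonicity of $\partial F$. By \eqref{eq:row}, we get $\dv\sum_R\pi_RW_R\leq-\varpi/|x|$. As $k\to\infty$, these fields converge boundedly to
\[
W_\tau=\frac{\sum\chi_RW_R}{\sum\chi_R},
\]
where both sums run over the rows satisfying \eqref{eq:active}. The divergence inequality passes to the limit. It also holds across the origin, because $W_\tau$ is bounded. Since $\nabla S_R^\tau=\nabla\psi_\tau$ a.e. on $\{S_R^\tau=\psi_\tau\}$ and subdifferentials are convex, $W_\tau\in\partial F(\nabla\psi_\tau)$ a.e. All the formulas are semialgebraic. This proves (2).

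\step{Step 3: the alternative.}
Let $\frac18\leq|x|\leq\frac14$. Choose $R$ as in \eqref{eq:active} with $\tau=4\varepsilon$, and let $[a,b]$ be the edge whose sector contains $x$. If $|y|\leq6\varepsilon h_+^2$ at $x$, Lemma~\ref{lem:row} gives
\[
\psi_{4\varepsilon}(x)-\psi_{2\varepsilon}(x)
\geq S_R^{4\varepsilon}(x)-S_R^{2\varepsilon}(x)\geq\varepsilon h(x)^2\geq\varepsilon c^2/64.
\]
Otherwise $|y|/2-2\varepsilon h_+^2\geq|y|/6$ at $x$. By Lemma~\ref{lem:row}(2), this quantity has a positive lower bound depending only on $c$ and $\varepsilon$. Let $w\in\{a,b\}$ be the point with the larger value of $\ell_w(x)$. Then $\ell_w$ exceeds all the other terms of $S_R^{2\varepsilon}$ at $x$ by a fixed amount. Hence $\psi_{2\varepsilon}\leq S_R^{2\varepsilon}=\ell_w$ on a ball of fixed radius about $x$, while $\ell_w(x)\leq S_R^{4\varepsilon}(x)=\psi_{4\varepsilon}(x)$. This proves (4), for $c_0$ small.
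\end{proof}

\section{Construction of the periodic Lagrangian}\label{sec:lagrangian}

We now fix the objects of Theorem~\ref{thm:calibration}. Choose $M$ so that $M-1$ bounds $|w|$ for $w\in Z$, as well as the Lipschitz constants in Theorem~\ref{thm:calibration}(1). A small parameter $\eta>0$ will be fixed in Section~\ref{sec:scales}. \emph{Constants denoted by $c$ and $C$ do not depend on $\eta$.}

\subsection{Wells along the faces}

Let $V_w$ be the barycenter of $\partial F(w)$. It is an interior point, so
\begin{equation}\label{eq:cone}
F(p)\geq F(w)+V_w\cdot(p-w)+c|p-w|.
\end{equation}
Choose a smooth even function $Q$ of period one such that
\[
\eta^2/2=Q(0)\leq Q\leq\eta,\qquad Q=\eta\ \text{ on }[\eta,1-\eta].
\]
Choose $C_0$ so that $\max\{F,|p|^2-C_0\}=F$ for $|p|\leq M+1$. Let $F_\sigma$ be the radial mollification of this maximum at a scale $\sigma\ll\eta^2$. Put
\begin{align*}
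G&=F_\sigma(p)+\sigma|p|^2,\\
G_w&=F(w)+V_w\cdot(p-w)+\sigma|p-w|^2+Q(u-w\cdot x).
\end{align*}
Let $\varrho$ be a smooth even probability density supported in $[-1,1]$. We define $L$ as the regularized maximum
\[
L(x,u,p)=\int_{\R^Z}\max\Bigl\{G,\ \max_{w\in Z}(G_w+\sigma s_w)\Bigr\}\prod_{w\in Z}\varrho(s_w)\,ds.
\]
Finally, set
\[
\omega=(1-\eta)\mathbf 1_{[\eta,1-\eta]},\qquad
\Omega(v)=\int_0^v\omega,\qquad [v]=\min\{1,v_+\}.
\]
Then $0\leq v-\Omega(v)\leq3\eta$ for $v\in[0,1]$.

\begin{lemma}\label{lem:L}
For small $\eta$ and then small $\sigma$, the function $L$ is smooth and satisfies \eqref{eq:moser}. It has period $1$ in $u$ and period $N$ in each $x_i$. If $u$ is a minimizer in $B_r$, so is $u^*$. Moreover:
\begin{enumerate}
\item $|p|^2-C\leq L\leq2|p|^2+C$, and $L=(1+\sigma)|p|^2+\mathrm{const}$ for $|p|\geq C$.
\item $L\geq F$ everywhere, and $L\leq F+2\eta$ for $|p|\leq M$.
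\item $L\geq G_w$, and $L(x,\ell_w(x),w)=F(w)+\eta^2/2$.
\item If $w\in Z$, $V\in\partial F(w)$, $v\in[0,1]$ and $q\in\R^3$, then
\begin{multline*}
L(x,\ell_w(x)+v,w+q)-L(x,\ell_w(x),w)\\
\geq\omega(v)V\cdot q+(1-\omega(v))V_w\cdot q+\tfrac12\eta^2\mathbf 1_{[\eta,1-\eta]}(v).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $L-G$ is a convolution in the variables $G_w-G$, so $L$ is smooth. Each of $G,G_w$ remains convex in $p$ after $\sigma|p|^2$ is subtracted, and hence $L_{pp}\geq2\sigma I$. For $|p|\geq C$ the term $G$ dominates. This gives (1), and then \eqref{eq:moser} follows from periodicity. The symmetry $u\mapsto u^*$ holds because $Q$ is even, $F\circ T=F$ and $V_{Tw}=TV_w$.

We have $L\geq G\geq F$. Since $\varrho$ has mean zero, also $L\geq G_w$. For $|p|\leq M$ we have $G\leq F+C\sigma$ and $G_w\leq F+\eta+C\sigma$, which proves (2). At $(x,\ell_w(x),w)$ we have $G_w=F(w)+\eta^2/2$. By \eqref{eq:cone}, this exceeds $G$ and every other $G_{w'}$ by more than $2\sigma$. This proves (3).

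For $v\notin[\eta,1-\eta]$, inequality (4) follows from (3). For $v\in[\eta,1-\eta]$, we use
\[
L\geq(1-\eta)F+\eta G_w\geq F(w)+(1-\eta)V\cdot q+\eta V_w\cdot q+\eta^2.\qedhere
\]
\end{proof}

Inequality (4) is of Modica--Mortola type. It has no negative constant term, and so it creates no error proportional to the volume of a face.

\subsection{Local estimates for minimizers}

Under \eqref{eq:moser}, bounded minimizers are smooth and satisfy interior $C^{1,\alpha}$ estimates; see \cite{GG,Mo}. The constants in these estimates depend on $\eta$. The following bound does not.

\begin{lemma}\label{lem:lipschitz}
If $u$ is a bounded minimizer in a ball of radius $\rho$, then $|\nabla u|\leq C(1+\rho^{-1}\sup|u|)$ in the concentric ball of radius $\rho/2$.
\end{lemma}

\begin{proof}
We use Bernstein's method. Take a standard cutoff $\zeta$ and consider $P=\zeta^2|\nabla u|^2+K\rho^{-2}u^2$. Where $|\nabla u|>C$, Lemma~\ref{lem:L}(1) shows that $u$ is harmonic, and there
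\[
\Delta P\geq\bigl(2K\rho^{-2}-8|\nabla\zeta|^2-|\Delta\zeta^2|\bigr)|\nabla u|^2>0
\]
for a large absolute constant $K$. At a maximum of $P$ we therefore have $\zeta=0$ or $|\nabla u|\leq C$.
\end{proof}

Next we use periodicity in $u$ to remove a single unit layer from a minimizer. Write $L(u)$ for $L(x,u,\nabla u)$.

\begin{lemma}\label{lem:band}
Let $u$ be a minimizer in a ball $B$, let $\psi$ be Lipschitz, and suppose that $\varphi=[u-\psi]$ belongs to $H^1_0(B)$. Then
\[
\int_{\{0<\varphi<1\}}\bigl(L(u)-L(\psi)\bigr)\leq0.
\]
\end{lemma}

\begin{proof}
The competitor $u-\varphi$ equals $u$ where $\varphi=0$, equals $u-1$ where $\varphi=1$, and equals $\psi$ elsewhere. Since $L(u-1)=L(u)$, only the last region contributes.
\end{proof}

The last estimate says that a small excursion above a face is in fact much smaller still. Its proof adapts the density estimate of Caffarelli and C\'ordoba \cite{CC}.

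\begin{lemma}\label{lem:density}
Given $\Lambda\geq1$, there are $\vartheta_0,C>0$, independent of $\eta$, with the following property. Let $w\in Z$ and $\rho\geq\eta^{-3}$, and let $u$ be a minimizer in $B_\rho(x_0)$ with $u-\ell_w\leq\Lambda\rho/4$. Then
\[
\int_{B_\rho(x_0)}[u-\ell_w]\leq\vartheta_0\rho^3
\quad\Longrightarrow\quad
\int_{B_{\rho/4}(x_0)}[u-\ell_w]\leq C\eta\rho^3.
\]
\end{lemma}

\begin{proof}
For $\rho/4\leq s\leq\rho/2$, put
\[
\psi=\ell_w+\Lambda(|x-x_0|-s)_+,\qquad
\varphi=[u-\psi],\qquad I(s)=\int\varphi.
\]
The function $\varphi$ has compact support in $B_\rho(x_0)$, and for almost every $s$
\[
I'(s)=\Lambda\,\bigl|\{0<\varphi<1\}\setminus B_s(x_0)\bigr|.
\]
On $\{0<\varphi<1\}\cap B_s(x_0)$, apply Lemma~\ref{lem:L}(4) with $q=\nabla\varphi$ and $V=V_w+cq/|q|$. This gives
\[
L(u)-L(\psi)\geq V_w\cdot\nabla\varphi+c|\nabla\Omega(\varphi)|+\tfrac12\eta^2\mathbf 1_{\{\eta\leq\varphi\leq1-\eta\}}.
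\]
By Lemma~\ref{lem:L}(1), the same inequality holds outside $B_s(x_0)$ after a constant $C$ is subtracted from the right-hand side. Since $\int\nabla\varphi=0$, Lemma~\ref{lem:band} yields
\[
\int|\nabla\Omega(\varphi)|+\eta^2\bigl|\{\eta\leq\varphi\leq1-\eta\}\bigr|\leq CI'(s).
\]
We have $\Omega(\varphi)\geq\frac12$ on $\{\varphi>1-\eta\}$. By the Sobolev inequality, this set has measure at most $C(I')^{3/2}$. Splitting $I$ according to the three ranges of $\varphi$, we find
\[
I\leq5\eta\rho^3+C\eta^{-2}I'+C(I')^{3/2}.
\]
Suppose that $I(\rho/4)\geq10\eta\rho^3$. Then on $[\rho/4,\rho/2]$ we have
\[
I'\geq c\min\{\eta^2I,\ I^{2/3}\}=cI^{2/3},
\]
because $\eta^2I^{1/3}\geq\eta^{7/3}\rho\geq1$. Integration gives $I(\rho/2)\geq c\rho^3$, which is impossible for small $\vartheta_0$. Hence $I(\rho/4)<10\eta\rho^3$, and the lemma follows.
\end{proof}

\section{Propagation of the saddle shape across scales}\label{sec:scales}

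At scale $r$ we use the barriers $\psi_\tau$ with $\tau$ comparable to $\varepsilon/r$. By the scaling law, Theorem~\ref{thm:calibration} applies in $B_r$ for $\tau\leq4\varepsilon/r$. The ramps have height quadratic in $|x|$. Consequently, passing from $r$ to $r/4$ allows us to multiply $\tau$ by four at no cost. One factor of two will be spent on an averaging argument and the other on Lemma~\ref{lem:density}.

Call $u\in H^1(B_r)$ \emph{admissible at scale $r$} if $|u|\leq Mr$ in $B_r$ and one of the following holds:
\begin{itemize}
\item $u$ is a minimizer in $B_r$;
\item $u$ is a minimizer in $B_{r/2}$, and $u\leq f$ and $u^*\leq f$ outside $B_{r/2}$.
\end{itemize}
We apply the estimates below to both $u$ and $u^*$. In the second case, the estimate for either function uses only its own bound by $f$ outside $B_{r/2}$.

\subsection{From a shell to the enclosed ball}

\begin{lemma}\label{lem:inward}
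Let $u$ be admissible at scale $r$, and let $\tau=\varepsilon/r$. Then
\[
\int_{B_{r/2}}\frac{\varpi}{|x|}\,[u-\psi_{2\tau}]
\leq C\eta r^2+\frac Cr\int_{B_r\setminus B_{r/2}}[u-\psi_\tau].
\]
\end{lemma}

\begin{proof}
For $\tau'\in[\tau,2\tau]$ and $\rho\in[r/2,3r/4]$, put
\[
\psi=\psi_{\tau'}+16M(|x|-\rho)_+,\qquad
\varphi=[u-\psi],\qquad\mathcal B=\{0<\varphi<1\}.
\]
Then $\varphi=0$ for $|x|\geq7r/8$. In the second case of admissibility, $\varphi=0$ outside $B_{r/2}$. In either case Lemma~\ref{lem:band} applies.

Let $K_w=\{\psi_{\tau'}=\ell_w\}$, and let $\mathcal A$ be the complement of $\bigcup_wK_w$ in $B_r$. The sets $K_w$ overlap only in null sets. Write $W=W_{\tau'}$. Define $Y=V_w$ on $K_w$ and $Y=W$ on $\mathcal A$.

\step{Step 1: a pointwise inequality.}
We claim that, almost everywhere on $\mathcal B$,
\begin{equation}\label{eq:pointwise}
\begin{split}
L(u)-L(\psi)\geq{}&W\cdot\nabla\Omega(\varphi)+Y\cdot\nabla\bigl(\varphi-\Omega(\varphi)\bigr)\\
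&-2\eta\mathbf 1_{\mathcal A\cap B_\rho}-C\mathbf 1_{B_r\setminus B_\rho}.
\end{split}
\end{equation}
On $K_w\cap B_\rho$ we have $\nabla\psi=w$ and $W\in\partial F(w)$, so this is Lemma~\ref{lem:L}(4). On $\mathcal A\cap B_\rho$, Lemma~\ref{lem:L}(2) gives
\[
L(u)\geq F(\nabla u)\geq F(\nabla\psi)+W\cdot\nabla\varphi\geq L(\psi)-2\eta+W\cdot\nabla\varphi.
\]
Outside $B_\rho$ the claim follows from Lemma~\ref{lem:L}(1), since $W$, $Y$ and $\nabla\psi$ are bounded.

\step{Step 2: integration.}
Theorem~\ref{thm:calibration}(2) gives
\[
\int W\cdot\nabla\Omega(\varphi)\geq\int\frac{\varpi}{|x|}\,\Omega(\varphi)
\geq\int_{B_{r/2}}\frac{\varpi}{|x|}\,[u-\psi_{2\tau}]-C\eta r^2.
\]
After rescaling to $B_1$, the fields $Y$ belong to one bounded semialgebraic family. By uniform finiteness for such families \cite{vdD}, the restriction of a component of $Y$ to a line has a bounded number of intervals of monotonicity, and hence uniformly bounded variation. Integrating by parts along coordinate lines, we obtain
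\[
\Bigl|\int Y\cdot\nabla\bigl(\varphi-\Omega(\varphi)\bigr)\Bigr|
\leq Cr^2\sup|\varphi-\Omega(\varphi)|\leq C\eta r^2.
\]
Lemma~\ref{lem:band} and \eqref{eq:pointwise} now imply
\begin{equation}\label{eq:beforeaverage}
\int_{B_{r/2}}\frac{\varpi}{|x|}\,[u-\psi_{2\tau}]
\leq C\eta r^2+2\eta|\mathcal B\cap\mathcal A\cap B_\rho|+C|\mathcal B\setminus B_\rho|.
\end{equation}

\step{Step 3: averaging over the barriers.}
Fix $x$. If $x\in\mathcal B\cap\mathcal A\cap B_\rho$, Theorem~\ref{thm:calibration}(3) gives
\[
0<u(x)-\ell_m(x)-\tau'h(x)^2<1,\qquad h(x)\geq c_0|x|,
\]
for one of finitely many pairs $(m,h)$. The corresponding values of $\tau'$ form a set of measure at most $C|x|^{-2}$. The average of $|\mathcal B\cap\mathcal A\cap B_\rho|$ over $(\tau',\rho)$ is therefore at most
\[
\frac C\tau\int_{B_r}|x|^{-2}\leq Cr^2.
\]
For fixed $x$ and $\tau'$, the values of $\rho$ with $x\in\mathcal B\setminus B_\rho$ form a set of measure at most $[u-\psi_\tau](x)/(16M)$. This set is empty if $|x|<r/2$. Averaging \eqref{eq:beforeaverage} proves the lemma.
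\end{proof}

\subsection{The induction on scales}

\begin{proposition}\label{prop:step}
There is a constant $C_1$ such that, for every sufficiently small $\eta$, there is $r_0\geq1$ with the following property. Let $r\geq r_0$ and $\tau=\varepsilon/r$. Suppose that $u$ is admissible at scale $r$ and
\begin{equation}\label{eq:H}
\int_{B_r\setminus B_{r/2}}\bigl([u-\psi_\tau]+[u^*-\psi_\tau]\bigr)\leq C_1\eta r^3.
\end{equation}
Then $u$ is admissible at scale $r/4$, and \eqref{eq:H} holds with $(r/4,4\tau)$ in place of $(r,\tau)$. Moreover,
\begin{equation}\label{eq:sup}
\max\{u,u^*\}\leq\psi_{2\tau}+r/50\qquad\text{in }B_{r/4}.
\end{equation}
\end{proposition}

\begin{proof}
We argue for $u$; the argument for $u^*$ is identical. Put $\theta=\min\{c_0,1/50\}$. We first show that there is $\vartheta>0$, independent of $\eta$, such that the conclusions follow from
\begin{equation}\label{eq:small}
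\int_{B_{r/2}}[u-\psi_{2\tau}]\leq\vartheta r^3.
\end{equation}

By Lemma~\ref{lem:lipschitz}, $|\nabla u|\leq C$ in $B_{r/3}$. If $u-\psi_{2\tau}>\theta r$ at a point of $B_{r/4}$, then $u-\psi_{2\tau}\geq\theta r/2\geq1$ on a ball of radius $cr$ about that point. This contradicts \eqref{eq:small} for small $\vartheta$. Hence
\begin{equation}\label{eq:theta}
u\leq\psi_{2\tau}+\theta r\qquad\text{in }B_{r/4}.
\end{equation}
Together with the same bound for $u^*$, this gives \eqref{eq:sup} and $|u|\leq Mr/4$ in $B_{r/4}$. So $u$ is admissible at scale $r/4$.

Now apply Theorem~\ref{thm:calibration}(4), rescaled, at the points of $B_{r/4}\setminus B_{r/8}$. Where the first alternative holds, \eqref{eq:theta} gives $[u-\psi_{4\tau}]=0$. Let $A_w$ be the set of points at which the second alternative holds with slope $w$, and put $\rho=c_0r$. On $A_w$ we have $[u-\psi_{4\tau}]\leq[u-\ell_w]$. For each $x_0\in A_w$,
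\[
\int_{B_\rho(x_0)}[u-\ell_w]\leq\int_{B_{r/2}}[u-\psi_{2\tau}]\leq\vartheta c_0^{-3}\rho^3.
\]
For small $\vartheta$ and large $r_0$, Lemma~\ref{lem:density} applies with $\Lambda=8M/c_0$. Each $A_w$ is covered by a bounded number of balls $B_{\rho/4}(x_0)$ with $x_0\in A_w$. Summing over these balls and over $w$, we obtain
\[
\int_{B_{r/4}\setminus B_{r/8}}[u-\psi_{4\tau}]\leq C_2\eta r^3,
\]
where $C_2$ depends on neither $\eta$ nor $C_1$. Take $C_1=128C_2$. Adding the estimate for $u^*$ gives \eqref{eq:H} at the next scale.

It remains to derive \eqref{eq:small} from \eqref{eq:H}. For any $a>0$, Lemma~\ref{lem:inward} gives
\[
\int_{B_{r/2}}[u-\psi_{2\tau}]
\leq\bigl|\{\varpi<a\}\cap B_1\bigr|\,r^3+\frac Ca(1+C_1)\eta r^3.
\]
Since $\varpi>0$ a.e., we can choose $a$ so that the first term is at most $\vartheta r^3/2$. We then choose $\eta$ so that the second term is at most $\vartheta r^3/2$ as well.
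\end{proof}

We fix such an $\eta$, and with it the Lagrangian $L$.

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Let $u$ be a minimizer in $B_\rho$ with boundary values $f$, where $\rho\geq r_0$. Extend it by $f$ outside $B_\rho$. By \eqref{eq:f}, $u^*=f^*\leq f$ outside $B_\rho$.

Let $k$ be an integer in $[(M-1)\rho,M\rho]$, and compare $u$ with $\min\{u,k\}$. Lemma~\ref{lem:L}(3) with $w=0$ gives
\[
0\geq\int_{\{u>k\}}\bigl(L(u)-L(k)\bigr)
\geq\int V_0\cdot\nabla(u-k)_++\sigma|\nabla(u-k)_+|^2.
\]
The linear term integrates to zero, so $u\leq k$. The same argument applies to $u^*$, and hence $|u|\leq M\rho$ in $B_\rho$. Thus $u$ is admissible at scale $2\rho$. Condition \eqref{eq:H} holds at this scale because its left-hand side vanishes.

Apply Proposition~\ref{prop:step} successively at all the scales $r=2\rho\,4^{-j}\geq r_0$. The resulting admissibility bounds give
\[
|u(x)|\leq M(4|x|+r_0).
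\]
If $r_0\leq|t|\leq\rho/3$, then $r/16\leq|td|\leq r/4$ for one of these scales, and in particular $r\leq25|t|$. By \eqref{eq:sup}, Theorem~\ref{thm:calibration}(1) and \eqref{eq:f},
\[
\max\{u(td),u^*(td)\}\leq-N|t|+|t|+\frac r{50}\leq-\frac{|t|}2.
\]
Since $d=(-1,1,0)$ and $u^*(td)=-u(t,t,0)$, this is \eqref{eq:saddle}.

Finally, replace $L(x,u,p)$ by $L(Nx,Nu,p)$ and $u(x)$ by $u(Nx)/N$. The new Lagrangian is $\Z^4$-periodic and satisfies \eqref{eq:moser}. The function $f$ and the inequalities \eqref{eq:saddle} are unchanged by this scaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=3$. The direct method gives, for each large $\rho$, a minimizer $u_\rho$ in $B_\rho$ with boundary values $f$. By Theorem~\ref{thm:dirichlet}, $|u_\rho|\leq C(1+|x|)$ uniformly in $\rho$. The interior $C^{1,\alpha}$ estimates give a sequence $\rho\to\infty$ along which $u_\rho$ converges in $C^1_{\rm loc}(\R^3)$. The limit $u$ is an entire minimizer, has linear growth, and satisfies \eqref{eq:saddle} for $|t|\geq r_0$. It is smooth, and Lemma~\ref{lem:lipschitz} on large balls shows that $\nabla u$ is bounded.

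For $n>3$, write $x=(x',x'')\in\R^3\times\R^{n-3}$ and take the Lagrangian $L(x',u,p')+|p''|^2$. By Fubini's theorem, $u(x')$ is a minimizer with the required properties.

If $u(x)=\alpha\cdot x+o(|x|)$, then $u(x)+u(-x)=o(|x|)$. This contradicts either inequality in \eqref{eq:saddle}.
\end{proof}

\medskip
\noindent\textbf{Declaration of AI use.}
The arguments and the text of this paper were produced by an AI model.

\end{document}
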